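\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\a{\alpha}
\def\g{\gamma}
\def\s{\sigma}
\def\k{\kappa}
\def\l{\lambda}
\def\e{\varepsilon}
\def\ph{\varphi}
\def\<{\langle}
\def\>{\rangle}
\def\tW{\tilde W}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\fka}{\mathfrak a}
\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BS}{\mathbb S}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CB}{\mathcal B}
\newcommand{\CF}{\mathcal F}
\newcommand{\CO}{\mathcal O}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\wt}{wt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
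\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Demazure powers and affine Deligne-Lusztig varieties]{Demazure powers and the topology of affine Deligne-Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bG$ be a reductive group over a local field of residual characteristic $p$. We determine the connected components of the closed affine Deligne-Lusztig variety $X_{\le w}(b)$ for every $b$ and every element $w$ of the Iwahori-Weyl group, and we prove that each component has the mod $p$ \'etale cohomology of a point. The proof replaces $w$ by a large Demazure power, which is controlled by the formula of He and Nie, and returns to $w$ by Smith theory. As applications, we prove the same acyclicity for the unions $X(\mu,b)_K$ at every parahoric level, and we compute the $p$-adic \'etale cohomology of the supersingular locus of the Siegel modular variety.
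\end{abstract}

\maketitle

\section*{Introduction}
Let $\bG$ be a connected reductive group over a non-archimedean local field $F$ of residual characteristic $p$. An element $w$ of the Iwahori-Weyl group $\tW$ and an element $b\in\bG(\breve F)$ define a closed affine Deligne-Lusztig variety $X_{\le w}(b)$. It consists of the points $g$ of the affine flag variety such that the relative position of $g$ and $b\s(g)$ is at most $w$.

Over a finite field, a criterion of Lusztig says that the closure of a Deligne-Lusztig variety is connected exactly when $w$ lies in no proper $\s$-stable standard parabolic subgroup (see \cite{BR}). Finding the connected components in the affine setting is one of the basic problems of the subject; see the survey \cite{He18}. Most of the work on it concerns two families.
\begin{enumerate}
\item The element $w$ is the longest one in a double coset $W_0t^\mu W_0$, so that the variety comes from the affine Grassmannian. This case is due to Viehmann \cite{Vi}, Chen, Kisin and Viehmann \cite{CKV}, and Nie \cite{Ni18}.
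\item The interval below $w$ is replaced by an admissible set, which gives the varieties $X(\mu,b)_K$. These were treated by He and Zhou \cite{HZ}, Chen and Nie \cite{CN}, Nie \cite{Ni21}, and, for all $p$-adic groups, by Gleason, Lim and Xu \cite{GLX}.
\end{enumerate}
There are also special classes of $w$ for which the geometry is explicit, as in \cite{He14} and \cite{HNY}. To our knowledge, the connected components for general $w$ have remained unknown, and there has been no general result on the higher mod $p$ cohomology, even in the two families above.

We settle both questions. Every connected component of every $X_{\le w}(b)$ has the mod $p$ cohomology of a point. If the Newton point of $b$ lies strictly below the generic Newton point of $w$, then the components are separated by the Kottwitz homomorphism. All other cases reduce to this one and to a trivial one, by an explicit recursion through Levi subgroups. The statement is Theorem \ref{main}, and the recursion is summarized in \S\ref{sec:comm}.

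The method comes from the work of He and Nie \cite{HN} on the Demazure product $\ast$. They observe that the generic Newton point is invariant under the cyclic shift $w_1\ast w_2\mapsto w_2\ast\s(w_1)$. They also remove a regularity hypothesis by enlarging an element in its own direction and undoing the enlargement afterwards. Their result shows that translation parts add under $\ast$, up to a weight in the quantum Bruhat graph. In particular, the error is bounded independently of the elements.

We follow the same plan for the varieties themselves. Cyclic shifts preserve mod $p$ homology, because the fibers of convolution maps are acyclic. To enlarge $w$, we pass to its $n$-th Demazure power and replace $b\s$ by $(b\s)^n$; these powers were used by He \cite{He21} to compute generic Newton points. The gap between the two Newton points is multiplied by $n$, while the error term stays bounded. For a split group and large $n$, it follows that the enlarged variety contains every stratum of the flag variety that carries mod $p$ homology. For a twisted group one needs, in addition, a sequence of cyclic shifts modeled on Birkhoff's curve shortening. To undo the enlargement, we realize $X_{\le w}(b)$ as the fixed locus of $\BZ/n$ on a space of $n$-gons, take $n$ to be a power of $p$, and apply Smith theory. Rotating the factors to recover a Frobenius from its power is familiar from cyclic base change, where it has been combined with Smith theory by Feng \cite{Fe}. Convolution with $\BF_p$-coefficients, including the role of admissible sets, was studied by Cass \cite{Ca}.

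The applications are in \S\ref{sec:3}. Proposition \ref{prop:adm} gives the acyclicity of the components of $X(\mu,b)_K$, and Corollary \ref{cor:O} gives the vanishing of the higher cohomology of the structure sheaf. Corollary \ref{cor:ss} identifies the $p$-adic \'etale cohomology of the supersingular locus in genus $g$ with the cohomology of $p$-arithmetic groups. Rationally it lives in degrees $0$ and $\lfloor g/2\rfloor$, although the locus has dimension $\lfloor g^2/4\rfloor$.

\section{Preliminary}

\subsection{Iwahori-Weyl groups}
Let $\breve F$ be the completed maximal unramified extension of $F$, with residue field $k$ and Frobenius $\s$. Put $\breve G=\bG(\breve F)$. Fix a maximal $\breve F$-split torus defined over $F$ and a $\s$-stable alcove $\fka$ in its apartment, with Iwahori subgroup $\breve I$. The choice of a special vertex of $\fka$ gives
\[\tW=X_*\rtimes W_0=W_a\rtimes\Omega .\]
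We write $\tilde\BS$ for the set of simple reflections of $W_a$, and $\k$ for the projection $\tW\to\Omega$ and for the Kottwitz homomorphism $\breve G\to\Omega$. If $K\subseteq\tilde\BS$ generates a finite group $W_K$, then $w_K$ is its longest element and $\breve P_K$ is the corresponding parahoric subgroup. The longest element of $W_0$ is $w_0$.

The group $W_a$ is the affine Weyl group of a reduced root system with simple roots $\a_i$, $i\in\Pi$. Let $V$ be the real span of the coroots. We identify it with the apartment of the reduced building so that $\fka$ lies in the dominant cone $V^+$. Let $\rho^\vee$ be half the sum of the positive coroots. For $\g\in V$ write $\g=\sum_i\g_i\a_i^\vee$, and write $\g\le\g'$ if $\g_i\le\g'_i$ for all $i$. Dominant vectors have nonnegative coordinates.

For $v\in\tW$, let $\l(v)\in V^+$ be the dominant conjugate of $v(0)$. If $v\le v'$, then $\l(v)\le\l(v')$. Conversely, if $\k(v)=\k(v')$ and $\l(v)\le\l(v')$, then the shortest (resp.\ longest) element of $W_0vW_0$ lies below that of $W_0v'W_0$.

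\subsection{Demazure product}
A subset of $\tW$ is \emph{closed} if it is finite, lies in one coset of $W_a$, and is a lower set for the Bruhat order. Examples are $[w]=\{v;v\le w\}$ and, for dominant $\mu\in X_*$, the admissible set $\Adm(\mu)=\bigcup_{x\in W_0}[t^{x(\mu)}]$.

The Demazure product is defined by $[v\ast v']=[v]\,[v']$. If $C$ and $D$ are closed, then so is the set of products $CD$, and we denote it by $C\ast D$. In such products we write $w$ for $[w]$. The $n$-th \emph{Demazure power} of a closed set or an element $A$ is
\[A^{\ast n}=A\ast\s(A)\ast\cdots\ast\s^{n-1}(A).\]

\begin{theorem}[{He-Nie \cite[Theorem 1.1 and \S2.5]{HN}}]\label{HN}
Let $\mu_1,\mu_2\in X_*$ be dominant and $x,y\in W_0$. Suppose that $t^{\mu_1}y$ is minimal in $W_0t^{\mu_1}y$ and $xt^{\mu_2}$ is maximal in $xt^{\mu_2}W_0$. Then $\mu=\mu_1+\mu_2-\wt(y^{-1},x)$ is dominant, and $(t^{\mu_1}y)\ast(xt^{\mu_2})\in W_0t^\mu$.
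\end{theorem}

Here $\wt(y^{-1},x)$ is the weight of a shortest path in the quantum Bruhat graph of $W_0$. It is a sum of positive coroots.

\subsection{Affine Deligne-Lusztig varieties}
Let $\Fl=\breve G/\breve I$, viewed as a perfect ind-scheme over $k$ (\cite{PR}, \cite{Zh}, \cite{BS}). Its connected components are the fibers $\Fl^\omega$ of $\k$. A subset of $\Fl^j$ is \emph{bounded} if it lies in a finite union of products of Schubert varieties. Bounded closed subsets are perfections of projective schemes.

Write $\inv(g,g')=v$ if $g^{-1}g'\in\breve I\dot v\breve I$. For closed sets $C,D$, we have $\inv(g,g')\in C\ast D$ if and only if there is $h$ with $\inv(g,h)\in C$ and $\inv(h,g')\in D$.

Let $b\in\breve G$. Then $\ph=b\s$ is a $k$-automorphism of $\Fl$, and $\inv(\ph g,\ph g')=\s(\inv(g,g'))$. For a finite set $C\subseteq\tW$, put
\[X_C(b)=X_C(\ph)=\{g\in\Fl;\ \inv(g,\ph g)\in C\}.\]
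We write $X_v$ and $X_{\le w}$ for $C=\{v\}$ and $C=[w]$. These are finite-dimensional and locally perfectly of finite type \cite{HV}, and the $\s$-centralizer $J_b$ of $b$ acts on them. If $C$ is closed and nonempty, then $X_C(b)$ can meet $\Fl^\omega$ only if $\omega$ belongs to
\[\Omega_{C,b}=\{\omega\in\Omega;\ \omega^{-1}\k(b)\s(\omega)=\k(C)\}.\]
This set is empty or a torsor under $\Omega^\s$. Everything above applies to $\ph^n$, if we work over the unramified extension of $F$ of degree $n$.

Let $\nu_b\in V^+$ be the image of the Newton point of $b$. Every $\s$-conjugacy class contains a lift of an element of $\tW$ \cite[Theorem 3.7]{He14}. Hence
\begin{equation}\label{eq:nub}
\nu_b=\lim_{n\to\infty}\tfrac1n\l(\inv(g,\ph^ng))\qquad\text{for every } g\in\Fl,
\end{equation}
since changing $g$ changes $\l(\inv(g,\ph^ng))$ by a bounded amount. The \emph{generic Newton point} $\nu_w\in V^+$ is $\nu_{b'}$, for $b'$ in the $\s$-conjugacy class that is dense in $\breve I\dot w\breve I$.

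For a locally closed subset $U\subseteq\Fl^j$, we define its mod $p$ homology by
\[H_i(U)=\varinjlim_Y H^i_c(U\cap Y,\BF_p)^\vee,\]
where $Y$ runs over the bounded closed subsets and the cohomology is \'etale. If $U$ is closed, then $H_0(U)=\BF_p[\pi_0(U)]$. A closed subset $U$ is \emph{acyclic} if $H_0(U)=\BF_p$ and $H_i(U)=0$ for $i>0$. In particular, an acyclic set is nonempty and connected.

We can now state our main result.

\begin{theorem}\label{main}
Let $w\in\tW$ and $b\in\breve G$.
\begin{enumerate}
\item Every connected component of $X_{\le w}(b)$ is acyclic.
\item If all coordinates of $\nu_w-\nu_b$ are positive, then $\k$ induces a bijection
\[\pi_0(X_{\le w}(b))\cong\Omega_{[w],b}.\]
\end{enumerate}
For all other pairs $(w,b)$, the set $\pi_0(X_{\le w}(b))$ is given by the finite recursion in \S\ref{sec:comm}.
\end{theorem}

\section{Proof of the main theorem}

\subsection{Reduction to quasi-split adjoint groups}\label{sec:red}
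The natural map from $\Fl^\omega$ to the corresponding component for $\bG_{\rm ad}$ is an isomorphism of perfect ind-schemes. For $\omega\in\Omega_{C,b}$, it identifies the parts of $X_C(b)$ and $X_{C_{\rm ad}}(b_{\rm ad})$ in these components. If $\bG$ is adjoint, then $\s=\Ad(\dot\tau)\circ\s_0$, where $\tau\in\Omega$ and $\s_0$ is the Frobenius of the quasi-split inner form. The variety $X_C(b)$ for $\s$ equals the variety $X_{C\tau}(b\dot\tau)$ for $\s_0$. These steps preserve $\nu_b$ and $\nu_w$; compare \cite[\S3.2]{HN}.

In the rest of this section we therefore assume that $\bG$ is quasi-split and adjoint. Then $\Omega$ is finite. We take the origin of $V$ to be $\s$-fixed, so that $\s$ acts linearly on $V$ and permutes $\Pi$. It has finite order on $\tW$.

\subsection{Growth of Demazure powers}\label{sec:growth}

\begin{lemma}\label{bound}
There is a constant $c$, depending only on the root system, such that the following hold for all $v,v'\in\tW$.
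\begin{enumerate}
\item $\l(v)+\l(v')-c\rho^\vee\le\l(v\ast v')\le\l(v)+\l(v')$.
\item If $\k(v)=\k(v')$ and $\l(v)+c\rho^\vee\le\l(v')$, then $v\le v'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) No term changes if we replace $v$ by the minimum of $W_0v$ and $v'$ by the maximum of $v'W_0$. Now apply Theorem \ref{HN}, noting that $\wt$ takes finitely many values.

(2) Take $c\ge4$, and let $v\in W_0t^\mu W_0$ with $\mu$ dominant. The element $t^{\mu+4\rho^\vee}w_0$ is the shortest in its double coset, so it lies below $v'$. It is the product of $t^{2\rho^\vee}$, $t^\mu$ and $t^{2\rho^\vee}w_0$, and the lengths add. Since $w_0\le t^{2\rho^\vee}$ and $1\le t^{2\rho^\vee}w_0$, it lies above $w_0t^\mu\ge v$.
\end{proof}

By Lemma \ref{bound} (1) and Fekete's lemma, applied along multiples of the order of $\s$, the limit $\bar\nu_w=\lim\frac1n\l(w^{\ast n})$ exists. It is $\s$-invariant, since $w^{\ast(n+1)}=w\ast\s(w^{\ast n})$. It is also invariant under the \emph{cyclic shift} $w_1\ast w_2\mapsto w_2\ast\s(w_1)$, since
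\[(w_1\ast w_2)^{\ast(n+1)}=w_1\ast(w_2\ast\s(w_1))^{\ast n}\ast\s^n(w_2).\]

Call an element \emph{standard} if it has the form $ux$, where $u$ lies in a finite group $W_K$, $x$ is minimal in $W_Kx$, $x\s(K)x^{-1}=K$, and $x_n=x\s(x)\cdots\s^{n-1}(x)$ has length $n\ell(x)$ for all $n$. By \cite{HN14} (see \cite[Theorem 2.3]{He14}), every element can be brought to a standard one by moves $v\mapsto v'=sv\s(s)$ with $s\in\tilde\BS$ and $\ell(v')\le\ell(v)$. A move with $v'\ne v$ is of one of two kinds.
\begin{enumerate}
\item[(a)] $\{v,v'\}=\{sy,y\s(s)\}$ with $\ell(v)=\ell(v')=\ell(y)+1$.
\item[(b)] $\ell(v')=\ell(v)-2$. For $v''=v'\s(s)$ we then have $v=s\ast v''$ and $v''\ast\s(s)=v''$.
\end{enumerate}
So $v$ is related by a cyclic shift to $v'$ in case (a), and to the shorter element $v''$ in case (b). By induction on the length, every element is connected to a standard one by cyclic shifts.

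If $w=ux$ is standard and $g\in X_w(b)$, then $w^{\ast n}$ and $\inv(g,\ph^ng)$ both lie in $W_Kx_n$. By \eqref{eq:nub},
\begin{equation}\label{eq:std}
X_w(b)=\emptyset\quad\text{if $w$ is standard and }\nu_b\ne\bar\nu_w.
\end{equation}
Generic Newton points are invariant under cyclic shifts \cite[Lemma 2.3]{HN}. Hence $\bar\nu_w=\nu_w$ for all $w$, which is a theorem of He \cite{He21}. Let $\g^\diamond$ denote the $\s$-average of $\g\in V$. Lemma \ref{bound} (1) gives
\begin{equation}\label{eq:avg}
\l(w)^\diamond\le\nu_w+c\rho^\vee .
\end{equation}
The same constant works when $\s$ is replaced by any of its powers. This uniformity is essential below.

\begin{lemma}\label{central}
Let $\mu\in X_*$ be dominant.
\begin{enumerate}
\item $\Adm(\mu)\ast C=C\ast\Adm(\mu)$ for every closed set $C$, and $w_0\ast\Adm(\mu)=[w_0t^\mu]$.
\item Let $A=\Adm(\mu)\ast w$ and $\nu_A=\mu^\diamond+\nu_w$. Then $\l(v)\le n\nu_A+o(n)$ uniformly for $v\in A^{\ast n}$, and there are $a_n\in A^{\ast n}$ with $\l(a_n)=n\nu_A+o(n)$.
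\end{enumerate}
\end{lemma}

\begin{proof}
(1) Conjugation by $\tW$ permutes the maximal elements $t$ of $\Adm(\mu)$. So $\Adm(\mu)$ commutes with $\Omega$. It commutes with $[s]$ for $s\in\tilde\BS$, because $st=(sts)s$ and $ts=s(sts)$. This proves the first claim. The closed set $w_0\ast\Adm(\mu)$ contains $w_0t^\mu$, and its maximal elements lie in $W_0t^\mu W_0$. This proves the second.

(2) By (1), $A^{\ast n}=\Adm(\mu)\ast\cdots\ast\Adm(\s^{n-1}\mu)\ast w^{\ast n}$. Take $a_n=t^{\mu+\cdots+\s^{n-1}\mu}\ast w^{\ast n}$ and apply Lemma \ref{bound} (1).
\end{proof}

In particular, $X_A(b)\ne\emptyset$ implies $\nu_b\le\nu_A$.

\subsection{Mod $p$ homology}\label{sec:hom}
We use the following standard facts.
\begin{enumerate}
\item If $U'$ is closed in $U$, there is a long exact sequence relating $H_*(U')$, $H_*(U)$ and $H_*(U\smallsetminus U')$.
\item A map that is proper over each bounded closed subset of its target and has acyclic fibers induces an isomorphism on $H_*$. This is proper base change.
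\item We have $H^*_c(\mathbb A^d,\BF_p)=0$ for $d>0$. Hence Schubert varieties are acyclic, and so is each $\Fl^\omega$.
\item Let $Y_\bullet=(Y_v)_{v\in C}$ be an increasing family of closed subsets of $\Fl^j$, indexed by a finite poset. Define $H_*(Y_\bullet)$ by replacing the constant sheaf with the complex whose term of degree $r$ is $\bigoplus_{v_0<\dots<v_r}\BF_{p,Y_{v_0}}$. Its stalk at $y$ is the cochain complex of the poset $\{v;y\in Y_v\}$. So the natural map $H_*(Y_\bullet)\to H_*(\bigcup Y_v)$ is an isomorphism if each of these posets is empty or has a least element. The construction is functorial for maps of families and for inclusions of subposets. A map of families that is an isomorphism on each $H_*(Y_v)$ is an isomorphism on $H_*(Y_\bullet)$.
\end{enumerate}

We also need Smith's theorem (see \cite[Chapter III]{Br}) in this setting.

\begin{lemma}\label{smith}
Let $n$ be a power of $p$. Let $U\subseteq\Fl^n$ be locally closed, finite-dimensional, and stable under cyclic permutation of the factors. Let $U_0$ be its intersection with the diagonal $\Fl$. If $H_*(U)=0$, then $H_*(U_0)=0$. If $U$ is closed and acyclic, then so is $U_0$.
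\end{lemma}

\begin{proof}
By induction on $n$, it suffices to treat the fixed locus $U^R$ of a rotation $R$ of order $p$. Let $\CF$ be the direct image of $\BF_p$ on $U/R$, and put $\CF_j=(1-R)^j\CF$. For $j=1$ and $j=p-1$, the sequence
\[0\to\CF_{p-j}\to\CF\to\CF_j\oplus\BF_{p,U^R}\to0\]
is exact, as one sees on stalks. Let $h^j_i$ be the dimension of the $i$-th homology of $U/R$ with coefficients in $\CF_j$. Then
\[h^j_i+\dim H_i(U^R)\le\dim H_i(U)+h^{p-j}_{i+1}.\]
All terms vanish for large $i$. By descending induction they are finite, and $\dim H_*(U^R)\le\dim H_*(U)$. Moreover, $\CF$ has a filtration with $p$ graded pieces $\CF_{p-1}$ and one piece $\BF_{p,U^R}$. So the Euler characteristics of $U$ and $U^R$ agree modulo $p$. Both claims follow.
\end{proof}

\subsection{Convolution fibers}
Call a closed set $A$ \emph{residuated} if, for every $y\in\tW$, the set $\{v;y\in v\ast A\}$ has a least element. We denote this element by $y/A$. It is increasing in $y$.

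\begin{lemma}\label{resid}
The sets $[w]$ and $\Adm(\mu)$ are residuated, and so are products of residuated sets.
\end{lemma}

\begin{proof}
We have $y/(A\ast B)=(y/B)/A$. Also $y/[\tau]=y\tau^{-1}$ for $\tau\in\Omega$, and $y/[s]=\min(y,ys)$ for $s\in\tilde\BS$ by the lifting property. So $[w]$ is residuated, and $(yz)/[z]=y$ whenever $\ell(yz)=\ell(y)+\ell(z)$.

Given $y$, choose $z$ maximal in $zW_0$ such that $z\fka$ and $y^{-1}\fka$ lie in opposite Weyl chambers. No wall separates $\fka$ from both alcoves, so $\ell(yz)=\ell(y)+\ell(z)$. Thus $y\in v\ast\Adm(\mu)$ if and only if $yz\in v\ast\Adm(\mu)\ast z$. By Lemma \ref{central} (1),
\[\Adm(\mu)\ast z=z\ast w_0\ast\Adm(\mu)=[z\ast w_0t^\mu].\]
Hence $y/\Adm(\mu)$ exists and equals $(yz)/[z\ast w_0t^\mu]$.
\end{proof}

\begin{lemma}\label{fiber}
Let $C,D$ be closed. Suppose that $C$ has a largest element or that $D$ is residuated. If $\inv(g,g')\in C\ast D$, then the set
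\[Z(C,D)=\{h\in\Fl;\ \inv(g,h)\in C,\ \inv(h,g')\in D\}\]
is acyclic.
\end{lemma}

\begin{proof}
First let $D=[v]$. If $\ell(v)=0$, then $Z(C,D)$ is a point. If $v\in\tilde\BS$, it is a point or a projective line. If $v=v's>v'$, consider the pairs $(h,h')$ with $\inv(g,h)\in C$, $\inv(h,h')\le v'$ and $\inv(h',g')\le s$. This space maps onto $Z(C,[v])$ and onto $Z(C\ast v',[s])$. Both maps have acyclic fibers, by induction. So $Z(C,[v])$ is acyclic. The case $C=[v]$ is symmetric.

Now let $D$ be residuated. Then $Z(C,D)$ is the union of the acyclic sets $Z([v],D)$, for $v\in C$ with $v\ge\inv(g,g')/D$. By \S\ref{sec:hom} (4), it has the homology of this poset, which has a least element.
\end{proof}

\subsection{Cyclic shifts}
The next lemma is a homological form of \cite[Lemma 2.3]{HN}. In part (2), the factorization is allowed to vary with the stratum.

\begin{lemma}\label{shift}
Let $A$ and $B$ be residuated.
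\begin{enumerate}
\item $H_*(X_{A\ast B}(\ph))\cong H_*(X_{B\ast\s(A)}(\ph))$.
\item Let $C\supseteq A\ast B$ be closed. For $v\in C$, let $u(v)$ be an element and $D(v)$ a closed set, both increasing in $v$, with $v\in u(v)\ast D(v)$. Assume that $u(v)\in A$ and $D(v)\subseteq B$ for $v\in A\ast B$. Let $C'$ be a closed set containing $B\ast\s(A)$ and all $D(v)\ast\s(u(v))$. If $H_*(X_{B\ast\s(A)}(\ph))\to H_*(X_{C'}(\ph))$ is injective, then so is $H_*(X_{A\ast B}(\ph))\to H_*(X_C(\ph))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit $\ph$ from the notation. Put
\[X(A,B)=\{(g,h)\in\Fl^2;\ \inv(g,h)\in A,\ \inv(h,\ph g)\in B\}.\]
The two projections map $X(A,B)$ onto $X_{A\ast B}$ and onto $X_{B\ast\s(A)}$. Their fibers are isomorphic to sets $Z(A,B)$ and $Z(B,\s(A))$. Lemma \ref{fiber} gives the isomorphism in (1), which we call $\Psi_0$.

For $v\in C$, let $Y_v$ be the set of $(g,h)\in X([u(v)],D(v))$ with $g\in X_{\le v}$. This is an increasing family, and $Y_v\to X_{\le v}$ has acyclic fibers by Lemma \ref{fiber}. So the first projection gives $H_*(Y_\bullet)\cong H_*(X_C)$, by \S\ref{sec:hom} (4). The second projection sends each $Y_v$ into $X_{C'}$. We obtain a map $\Psi:H_*(X_C)\to H_*(X_{C'})$. For $v$ in the subposet $A\ast B$ we have $Y_v\subseteq X(A,B)$. By functoriality $\Psi\iota=\iota'\Psi_0$, where $\iota$ and $\iota'$ are induced by $A\ast B\subseteq C$ and $B\ast\s(A)\subseteq C'$. Thus $\iota$ is injective if $\iota'$ is.
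\end{proof}

The reduction method of Deligne and Lusztig (see \cite{GH} for the affine case) becomes very simple modulo $p$.

\begin{lemma}\label{vanish}
If $\nu_v\ne\nu_b$, then $H_*(X_v(b))=0$.
\end{lemma}

\begin{proof}
We use induction on $\ell(v)$ and the moves of \S\ref{sec:growth}. Standard elements are covered by \eqref{eq:std}. In case (a), both $X_v(b)$ and $X_{v'}(b)$ are isomorphic to the space of pairs $(g,h)$ with $\inv(g,h)=s$ and $\inv(h,\ph g)=y$.

In case (b), a point $g\in X_v(b)$ determines unique $h,h'$ with $\inv(g,h)=s$, $\inv(h,h')=v'$ and $\inv(h',\ph g)=\s(s)$. This gives a map from $X_v(b)$ to
\[\{(h,h');\ \inv(h,h')=v',\ \inv(h',\ph h)\le\s(s)\}.\]
In a fiber, $\ph g$ runs over the line of type $\s(s)$ through $h'$, with the points $h'$ and $\ph h$ removed. Over the closed locus $h'=\ph h$ the fibers are affine lines, so this part has no homology. The complementary locus is isomorphic to $X_{v''}(b)$, and over it we have a $\mathbb P^1$-bundle with two disjoint sections removed. Hence $H_i(X_v(b))\cong H_{i-1}(X_{v''}(b))$. Since $\nu_{v''}=\nu_v$, the induction applies.
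\end{proof}

\subsection{Large Demazure powers}

\begin{proposition}\label{prop:deep}
Let $A=\Adm(\mu)\ast w$, and assume that all coordinates of $\nu_A-\nu_b$ are positive. Then $H_*(X_{A^{\ast n}}(\ph^n))\to H_*(\Fl)$ is injective for all large $n$.
\end{proposition}

\begin{proof}
Write $A_n=A^{\ast n}$, $\Lambda=\nu_A$ and $\eta=\min_i(\Lambda-\nu_b)_i>0$. We let $n$ run through one residue class modulo the order of $\s$, so that $\s^n$ acts on $\Pi$ by a fixed permutation $\theta$, of order $r$. For a closed set $C\subseteq W_aA_n$, write $H(C)=H_*(X_C(\ph^n))$.

\smallskip
\emph{Step 1: the strata that carry homology.} Let $S_n$ be the set of $v\in W_aA_n$ whose generic Newton point for $\s^n$ is at most $n\nu_b$. It is a lower set. By \eqref{eq:avg} for $\s^n$, we have
\begin{equation}\label{eq:S}
\tfrac1r\textstyle\sum_{j=0}^{r-1}\theta^j\l(v)\le n\nu_b+c\rho^\vee\qquad\text{for }v\in S_n.
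\end{equation}
So $S_n$ is finite. The Newton point of $\ph^n$ is $n\nu_b$. Removing maximal elements one at a time, we deduce from Lemma \ref{vanish} that
\begin{equation}\label{eq:skel}
H(C)\cong H(C')\quad\text{if }C\subseteq C'\text{ and }C\cap S_n=C'\cap S_n.
\end{equation}
The colimit of all $H(C)$ is the homology of a union of components of $\Fl$. It therefore suffices to show that $H(A_n)\to H(A_n\cup S_n)$ is injective. If $\theta=1$, then $S_n\subseteq A_n$ for large $n$, by \eqref{eq:S} and Lemmas \ref{bound} (2) and \ref{central} (2), and we are done. The remaining steps deal with general $\theta$.

Consider sequences of closed sets $C_n\subseteq W_aA_n$ on which $\l/n$ is uniformly bounded. The \emph{limit set} of such a sequence consists of the accumulation points of the sequences $\l(v_n)/n$ with $v_n\in C_n$. Call a set $E\subseteq V^+$ \emph{good} if, for each such sequence with limit set contained in $E$, the map $H(A_n)\to H(A_n\cup C_n)$ is injective for large $n$. For real $t$, $\e>0$ and $1\le j\le r$, define
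\[E(t)=\{\g\in V^+;\ \g_i\le\Lambda_i+t\text{ for all }i\},\]
and let $E(t,j,\e)$ be the set of $\g\in E(t)$ such that each $\theta$-orbit contains an index $i$ with
\[\g_{i'}\le\Lambda_{i'}+t-\e\qquad\text{for }i'=i,\theta i,\dots,\theta^{j-1}i.\]
Note that $E(t,r,\e)=E(t-\e)$. By \eqref{eq:S}, the limit set of $(S_n)$ lies in $E(t_0)$, where $t_0=r\max_i(\nu_b)_i$. We must show that $E(t_0)$ is good. Put $M=t_0+\max_i\Lambda_i$. We claim the following.
\begin{enumerate}
\item[(i)] $E(t)$ is good for $t<0$.
\item[(ii)] If $t\ge0$ and $E(t,1,\eta)$ is good, then $E(t)$ is good.
\item[(iii)] If $0\le t\le t_0$, $0<\e\le M$, $j<r$ and $E(t,j+1,\e^2/2M)$ is good, then $E(t,j,\e)$ is good.
\end{enumerate}
Set $\e_1=\eta$ and $\e_{j+1}=\e_j^2/2M$. By (ii) and (iii), if $0\le t\le t_0$ and $E(t-\e_r)$ is good, then $E(t)$ is good. Together with (i), this proves that $E(t_0)$ is good.

In (i), we have $C_n\subseteq[a_n]\subseteq A_n$ for large $n$, by Lemma \ref{bound} (2). In (ii), we may replace $C_n$ by $C_n\cap S_n$, by \eqref{eq:skel}. The new limit set lies in $E(t,1,\eta)$, by \eqref{eq:S}. It remains to prove (iii).

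\smallskip
\emph{Step 2: a cyclic shift by a small fraction.} Let $\g\in V^+$ and $\omega\in\Omega$. Round up each coordinate of $\g+N\rho^\vee$ so as to obtain a coweight $\mu'$ with $\k(t^{\mu'})=\omega$. Here $N$ is a constant, large enough for $\mu'$ to be always dominant. Put $\lceil\g\rceil_\omega=w_0t^{\mu'}$. This element is increasing in $\g$, and $\g\le\l(\lceil\g\rceil_\omega)\le\g+O(1)$.

Let $a=\e/2M$. Choose $m=an+O(1)$ divisible by $|\Omega|$ times the order of $\s$ on $\tW$. Then $A_m\subseteq W_a$, and
\[A_n=A_m\ast A_{n-m}=A_{n-m}\ast\s^n(A_m).\]
By Lemma \ref{central} (2), there are numbers $d_n=o(n)$ with $d_n\ge2c$ and
\[(1-a)\l(v)+2c\rho^\vee\le\l(a_{n-m})+d_n\rho^\vee\qquad\text{for all }v\in A_n.\]
For $v\in W_aA_n$, put
\[\tilde u(v)=\lceil a\l(v)+d_n\rho^\vee\rceil_1,\qquad \tilde y(v)=\lceil(1-a)\l(v)\rceil_{\k(v)}.\]
The two parts of Lemma \ref{bound} show that $v\le\tilde u(v)\ast\tilde y(v)$. If $v\in A_n$, they also show that $v\le\tilde u(v)\ast a_{n-m}$, and hence $v/A_{n-m}\le\tilde u(v)$. Define
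\begin{align*}
u(v)&=v/A_{n-m},& D(v)&=[v]\cap A_{n-m}&&\text{if }v\in A_n,\\
u(v)&=\tilde u(v),& D(v)&=([v]\cap A_{n-m})\cup[\tilde y(v)]&&\text{if }v\notin A_n.
\end{align*}
Both are increasing in $v$, by the last inequality. Let $v\in A_n$. Then $u(v)\in A_m$. By the subword property, $v=u'y'$ with $u'\le u(v)$, $y'\in A_{n-m}$ and $\ell(v)=\ell(u')+\ell(y')$. Since $u'\in W_a$, we have $y'\le v$. Thus $v\in u(v)\ast D(v)$ in all cases.

Now let $(C_n)$ have its limit set in $E(t,j,\e)$, and put
\[C'_n=\textstyle\bigcup_{v\in C_n}D(v)\ast\s^n(u(v)).\]
Apply Lemma \ref{shift} (2) to $\ph^n$, with the residuated sets $A_m$, $A_{n-m}$ and the closed sets $A_n\cup C_n$, $A_n\cup C'_n$. It shows that $H(A_n)\to H(A_n\cup C_n)$ is injective if $H(A_n)\to H(A_n\cup C'_n)$ is.

\smallskip
\emph{Step 3: the limit set after the shift.} By Lemmas \ref{bound} (1) and \ref{central} (2), $\l/n$ is uniformly bounded on $C'_n$. By the same lemmas, for each $\g'$ in the limit set of $(C'_n)$ there is $\g\in E(t,j,\e)$ such that
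\[\g'_i\le\max\bigl\{\min\{\g_i,(1-a)\Lambda_i\},\,(1-a)\g_i\bigr\}+a\g_{\theta^{-1}i}\qquad\text{for all }i.\]
Since $t\ge0$ and $0\le\g_i\le M$, we get
\[\g'_i\le(1-a)(\Lambda_i+t)+a\g_{\theta^{-1}i}\qquad\text{and}\qquad\g'_i\le\g_i+\e/2.\]
As $\Lambda$ is $\theta$-invariant, the first inequality gives $\g'\in E(t)$. Fix an orbit, and let $i$ be the index for $\g$ in the definition of $E(t,j,\e)$. The second inequality gives $\g'_{i'}\le\Lambda_{i'}+t-\e/2$ for $i'=i,\dots,\theta^{j-1}i$. The first gives $\g'_{i'}\le\Lambda_{i'}+t-a\e$ for $i'=\theta^ji$. Since $a\e=\e^2/2M\le\e/2$, we have $\g'\in E(t,j+1,\e^2/2M)$. This proves (iii).
\end{proof}

\subsection{Descent from Demazure powers}
For a residuated set $A$, put
\[P_n(A)=\{(h_i)_{i\in\BZ/n}\in\Fl^n;\ \inv(h_i,\ph h_{i+1})\in A\text{ for all }i\}.\]
This set is stable under cyclic permutation, and its intersection with the diagonal is $X_A(b)$. In the coordinates $g_i=\ph^ih_i$, $0\le i\le n$, it consists of the chains with $\inv(g_i,g_{i+1})\in\s^i(A)$ and $g_n=\ph^ng_0$. Forget $g_1,\dots,g_{n-1}$ one at a time and apply Lemma \ref{fiber}. We find that $P_n(A)$ is finite-dimensional and that the projection to $h_0$ induces
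\begin{equation}\label{eq:P}
H_*(P_n(A))\cong H_*(X_{A^{\ast n}}(\ph^n)).
\end{equation}

\begin{proposition}\label{prop:irr}
Let $A=\Adm(\mu)\ast w$, and assume that all coordinates of $\nu_A-\nu_b$ are positive. Then $X_A(b)\cap\Fl^\omega$ is acyclic for every $\omega\in\Omega_{A,b}$.
\end{proposition}

\begin{proof}
Fix $g\in\Fl^\omega$ and let $n$ be a large power of $p$. The element $\inv(g,\ph^ng)$ lies in $W_aA^{\ast n}$. It lies in $A^{\ast n}$, by \eqref{eq:nub} and Lemmas \ref{bound} (2) and \ref{central} (2). So $X_{A^{\ast n}}(\ph^n)\cap\Fl^\omega$ is nonempty, and it is acyclic by Proposition \ref{prop:deep}. By \eqref{eq:P}, the part of $P_n(A)$ with $h_0\in\Fl^\omega$ is acyclic. Since $\omega\in\Omega_{A,b}$, all $h_i$ lie in $\Fl^\omega$ on this part, so it is stable under cyclic permutation. Now apply Lemma \ref{smith}.
\end{proof}

\begin{proposition}\label{prop:std}
Connect $w$ by cyclic shifts to a standard element $ux$. Let $K$ be the smallest $\Ad(x)\s$-stable set of simple reflections with $u\in W_K$. Then $w_Kx$ is standard, $\nu_{w_Kx}=\nu_w$, and $H_*(X_{\le w}(b))\cong H_*(X_{\le w_Kx}(b))$ for every $b$.
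\end{proposition}

\begin{proof}
By Lemma \ref{shift} (1), we may assume $w=ux$. Put $\delta=\Ad(x)\s$. Then $w^{\ast n}=u\ast\delta(u)\ast\cdots\ast\delta^{n-1}(u)\ast x_n$. Each element of $K$ occurs in a reduced word for at least one of any $|K|$ consecutive factors $\delta^i(u)$. So $w^{\ast n}=w_K\ast x_n=(w_Kx)^{\ast n}$ for large $n$. By \eqref{eq:P}, the complement of $P_n([w])$ in $P_n([w_Kx])$ has no homology. Take $n$ to be a power of $p$. By Lemma \ref{smith}, the complement of $X_{\le w}(b)$ in $X_{\le w_Kx}(b)$ has no homology either.
\end{proof}

\subsection{Reduction to Levi subgroups}\label{sec:levi}
Let $w=w_Kx$ be standard. Suppose that $Z\subseteq\Pi$ is nonempty and $\s$-stable, and that
\begin{equation}\label{eq:dec}
(\nu_w)_i=(\nu_b)_i\quad\text{and}\quad\<\a_i,\nu_b\>>0\qquad\text{for all }i\in Z.
\end{equation}
Let $\bL$ be the standard Levi subgroup of type $\Pi\smallsetminus Z$, and put $\breve L=\bL(\breve F)$. Let $\tW_L\subseteq\tW$ be its Iwahori-Weyl group, with base alcove $\fka_L\supseteq\fka$ and Bruhat order $\le_L$. Fix an inner product on $V$ invariant under $W_0$ and $\s$. Let $\xi$ be the unit vector in the direction of the sum of the fundamental coweights indexed by $Z$. Then $\s\xi=\xi$ and $(\xi,\nu_b)=(\xi,\nu_w)$.

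After $\s$-conjugation, $b$ lifts an element of $\tW$ such that some power $\ph^n$ acts on $V$ as the translation by $n\nu_b$. The linear part of this element fixes $\nu_b$, so $b\in\breve L$.

In each of the finitely many double cosets in $\tW_L\backslash\tW/W_K$, choose a representative $y$ with $y\fka\subseteq\fka_L$. After translating $y$ far in the direction $\xi$, we may assume that
\begin{equation}\label{eq:far}
\a>1\text{ on }yv\fka,\quad\text{for all $v\le w$ and all positive roots $\a$ outside $\bL$.}
\end{equation}
Call $y$ \emph{relevant} if there is $v\in\tW_L$ with
\[v\s(y)\in(y\ast w)W_{\s(K)}\qquad\text{and}\qquad(\xi,v(0))=(\xi,\nu_w).\]
Such elements $v$ form a coset of $\tW_L\cap\s(yW_Ky^{-1})$. This group is the stabilizer of the vector $\xi$ in a finite reflection group. It is therefore generated by the reflections in the walls of $\bL$ through a point of the closure of $\fka_L$. So the coset has a largest element for $\le_L$, which we call $w_y$.

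The following is a Hodge-Newton decomposition for $X_{\le w}(b)$. The first step of the proof transfers Katz's argument \cite{Ka} to the building; see \cite{GHN} for the case of admissible sets.

\begin{proposition}\label{prop:levi}
We have $H_*(X_{\le w}(b))\cong\bigoplus_{y\text{ relevant}}H_*(X^{\bL}_{\le w_y}(b))$.
\end{proposition}

\begin{proof}
Let $e$ be a point in the closure of $\fka$ whose stabilizer in $W_a$ is $W_K$. Let $\CB$ be the building and $d:\CB\times\CB\to V^+$ the vector distance. Recall that $d(e,ve)$ is increasing in $v$ for the Bruhat order. For sufficiently divisible $n$, the map $\s^n$ is trivial on $V$, the element $x_n$ is a translation, and $w^{\ast n}\in W_Kx_n$. For these $n$,
\begin{equation}\label{eq:perm}
(\xi,d(e,ve))\le n(\xi,\nu_w)\qquad\text{for all }v\le w^{\ast n}.
\end{equation}

\emph{Step 1: if $g\in X_{\le w}(b)$, then $f=ge$ lies in $\CB_L=\breve L\cdot V$.} Let $\beta_\pm$ be the Busemann functions of the directions $\pm\xi$, normalized to be $\mp(\xi,\cdot)$ on $V$. They are invariant under the unipotent radicals $N^\pm$ of the parabolic subgroups fixing these directions. On $\CB_L$ we have $\beta_+=-\beta_-$, and $\ph$ increases $\beta_-$ by $(\xi,\nu_b)$.

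By the Iwasawa decomposition, $f=u^+f^+=u^-f^-$ with $u^\pm\in N^\pm$ and $f^\pm\in\CB_L$. By \eqref{eq:dec}, the elements $\ph^nu^-\ph^{-n}$ and $\ph^{-n}u^+\ph^n$ tend to $1$. For large $n$, the first fixes $f$ and the second fixes $f^-$. Hence $d(f,\ph^nf)=d(f,\ph^nf^-)=d(f^+,\ph^nf^-)$. Now \eqref{eq:perm} gives
\begin{align*}
n(\xi,\nu_w)\ge(\xi,d(f^+,\ph^nf^-))&\ge\beta_-(\ph^nf^-)-\beta_-(f^+)\\
&=n(\xi,\nu_b)+\beta_-(f)+\beta_+(f).
\end{align*}
The function $\beta_++\beta_-$ is nonnegative by the triangle inequality, so it vanishes at $f$. Thus the rays from $f$ towards $\xi$ and $-\xi$ form a geodesic line. These rays are $t\mapsto u^\pm(f^\pm\pm t\xi)$, so they eventually lie in $\CB_L$. As $\CB_L$ is convex, $f\in\CB_L$.

\smallskip
\emph{Step 2: the pieces.} The variety $X_{\le w}(b)$ is the preimage of a closed subset $\bar X$ of $\breve G/\breve P_K$. By Step 1, $\bar X$ lies in the union of the finitely many disjoint closed orbits $\breve L\dot y\breve P_K/\breve P_K$. Each orbit is a partial affine flag variety of $\bL$. The preimage of $\bar X$ under the map $\Fl_{\bL}\to\breve G/\breve P_K$, $m\mapsto m\dot y$, is $X^{\bL}_{C_y}(b)$, where
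\[C_y=\{v\in\tW_L;\ y^{-1}v\s(y)\le w,\ (\xi,v(0))=(\xi,\nu_w)\}.\]
The second condition may be imposed because $m^{-1}b\s(m)$ and $b$ shift $\beta_-$ by the same amount. The fibers of $X_{\le w}(b)\to\bar X$ and of $\bigsqcup_yX^{\bL}_{C_y}(b)\to\bar X$ are flag varieties. It remains to show that $C_y=\{v;v\le_Lw_y\}$ if $y$ is relevant, and that $C_y$ is empty otherwise.

Since $y\fka$ and $\s(y)\fka$ lie in $\fka_L$, the set $C_y$ is a lower set for $\le_L$. If $y$ is relevant, then $w_y\in C_y$, because $y\ast w\in y[w]$ and $[w]W_{\s(K)}=[w]$.

\smallskip
\emph{Step 3: if $v\in C_y$, then $y$ is relevant and $v\le_Lw_y$.} Let $\psi=v\s$, acting on $V$ and on $\tW$. We have $y^{-1}\psi(y)\le w$. So $y^{-1}\psi^{n-1}(z)\le w^{\ast n}$ for every $z\in y[w]$. Since $\psi$ increases $(\xi,\cdot)$ by $(\xi,\nu_w)$, we get from \eqref{eq:perm} that
\[(n-1)(\xi,\nu_w)+(\xi,z\s(e))-(\xi,ye)\le n(\xi,\nu_w).\]
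Equality holds for $z_0=v\s(y)$. Hence $z_0$ maximizes $(\xi,z\s(e))$ on $y[w]$.

Next, for each $z\in y[w]$ other than $y\ast w$, there is a reflection $\tau$ with $z<\tau z\in y[w]$. This holds for arbitrary $y$ and $w$, by induction on $\ell(w)$. Indeed, let $w=w's>w'$. If $zs>z$, take $\tau z=zs$. If $zs<z$ and $z\in y[w']$, then $z\ne y\ast w'$, and the induction applies to $z$. If $zs<z$ and $z\notin y[w']$, then $zs\in y[w']$ and $zs\ne y\ast w'$. So there is $\tau$ with $zs<\tau zs\in y[w']$. Since $\tau zs\ne z$, we also have $z<\tau z\in y[w]$.

We thus obtain a chain $z_0<z_1<\dots<z_l=y\ast w$ in $y[w]$, with $z_{i+1}=\tau_iz_i$ for reflections $\tau_i$. Put $f_i=z_i\s(e)$. If $\tau_i\in\tW_L$, then $(\xi,f_{i+1})=(\xi,f_i)$. Otherwise \eqref{eq:far} gives $(\xi,f_{i+1})\ge(\xi,f_i)$, with equality only if $f_{i+1}=f_i$. By the maximality of $z_0$, each step with $f_{i+1}\ne f_i$ has $\tau_i\in\tW_L$, and then $f_i$ lies strictly on the same side of the wall as $\fka_L$. Apply these reflections successively to $v$. Each one increases the element for $\le_L$, and we arrive at $v'\ge_Lv$ with $v'\s(y)\s(e)=(y\ast w)\s(e)$. Since $v'\s(y)$ and $y\ast w$ have the same image in $\Omega$, we have $v'\s(y)\in(y\ast w)W_{\s(K)}$. So $y$ is relevant and $v\le_Lv'\le_Lw_y$.
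\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec:proof}
Part (2) is Proposition \ref{prop:irr} with $\mu=0$.

We prove (1) for all reductive groups, by induction on $|\Pi|$. By \S\ref{sec:red} and the K\"unneth formula, we may assume that $\bG$ is quasi-split, adjoint and simple over $F$. By Proposition \ref{prop:std}, we may assume that $w=w_Kx$ is standard. We may also assume that $X_{\le w}(b)\ne\emptyset$, so that $\nu_b\le\nu_w$. One of the following holds.
\begin{enumerate}
\item[(I)] All coordinates of $\nu_w-\nu_b$ are positive.
\item[(II)] $\nu_w=\nu_b=0$.
\item[(III)] There is a nonempty $\s$-stable set $Z$ satisfying \eqref{eq:dec}.
\end{enumerate}
Indeed, let $Z_0=\{i;(\nu_w)_i=(\nu_b)_i\}$. If (I) and (III) fail, then $Z_0\ne\emptyset$, and $\<\a_i,\nu_b\>=0$ for $i\in Z_0$. For such $i$,
\[0\le\<\a_i,\nu_w\>=\textstyle\sum_{j\notin Z_0}(\nu_w-\nu_b)_j\<\a_i,\a_j^\vee\>.\]
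So $i$ has no neighbor outside $Z_0$ in the Dynkin diagram. As $Z_0$ is $\s$-stable, it equals $\Pi$, and (II) holds.

Case (I) is Proposition \ref{prop:irr}. In case (II) we have $\ell(x)=0$. By Lang's theorem for $\Ad(\dot x)\s$ on $\breve P_K$, we may take $b=\dot x$, and then $X_{\le w}(b)$ is a disjoint union of copies of the flag variety $\breve P_K/\breve I$, indexed by $J_b/(J_b\cap\breve P_K)$. Case (III) follows from Proposition \ref{prop:levi} and the induction hypothesis for $\bL$. \qed

\subsection{Some comments}\label{sec:comm}
The isomorphisms in Propositions \ref{prop:std} and \ref{prop:levi} come from chains of $J_b$-equivariant morphisms. In degree zero they are therefore bijections between sets of connected components. This gives the recursion announced in Theorem \ref{main}. Reduce to a simple quasi-split adjoint group by \S\ref{sec:red}, and replace $w$ by $w_Kx$. The variety is empty unless $\Omega_{[w],b}\ne\emptyset$ and $\nu_b\le\nu_w$. Under these conditions,
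\[\pi_0(X_{\le w}(b))\cong\begin{cases}\Omega_{[w],b}&\text{in case (I)},\\ J_{\dot x}/(J_{\dot x}\cap\breve P_K)&\text{in case (II)},\\ \bigsqcup_{y\text{ relevant}}\pi_0(X^{\bL}_{\le w_y}(b))&\text{in case (III)}.\end{cases}\]
In case (II) we use that a basic class is determined by its Kottwitz invariant, so that $b$ is $\s$-conjugate to $\dot x$.

It is essential to use coefficients of characteristic $p$. The Deligne-Lusztig curve of the unitary group in three variables is a Fermat curve of positive genus, and it occurs as a connected component of some $X_{\le w}(1)$. For this curve, Theorem \ref{main} recovers the fact that the $p$-rank is zero. The mod $p$ cohomology of classical Deligne-Lusztig varieties for $\mathrm{GL}_n$ was computed by Wang \cite{Wa}. We make no claim about the connected components of the locally closed strata $X_w(b)$.

\section{Applications}\label{sec:3}
In this section $\bG$ is again an arbitrary connected reductive group over $F$.

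\subsection{Admissible sets}
Let $\mu\in X_*$ be the dominant element attached to a conjugacy class of cocharacters of $\bG$. Let $K\subseteq\tilde\BS$ be $\s$-stable with $W_K$ finite. Put
\[X(\mu,b)_K=\{g\in\breve G/\breve P_K;\ g^{-1}b\s(g)\in\breve P_K\Adm(\mu)\breve P_K\}.\]
The connected components of these varieties are the subject of \cite{HZ}, \cite{CN}, \cite{Ni21} and \cite{GLX}. Our concern is the homology in positive degrees.

\begin{proposition}\label{prop:adm}
Every connected component of $X(\mu,b)_K$ is acyclic.
\end{proposition}

\begin{proof}
We use induction on $|\Pi|$, and may assume that $\bG$ is adjoint and simple over $F$. By Lemma \ref{central} (1), the preimage of $X(\mu,b)_K$ in $\Fl$ is $X_A(b)$, where $A=\Adm(\mu)\ast w_K$. The two spaces have the same homology. On the quasi-split inner form, $A$ becomes $\Adm(\mu)\ast(w_K\tau)$, so $\nu_A=\mu^\diamond$. The three cases of \S\ref{sec:proof} apply with $\mu^\diamond$ in place of $\nu_w$.

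Case (I) is Proposition \ref{prop:irr}. In case (II) we have $\mu=0$, and Theorem \ref{main} applies. In case (III), the pair $(\mu,b)$ is Hodge-Newton decomposable. By \cite[Theorem A]{GHN}, $X(\mu,b)_K$ is then a finite disjoint union of open and closed subsets, each isomorphic to a variety $X^{\mathbf M}(\mu',b')_{K'}$ for a proper Levi subgroup $\mathbf M$. The induction hypothesis applies to these.
\end{proof}

\subsection{Cohomology of the structure sheaf}

\begin{corollary}\label{cor:O}
Let $X$ be a connected component of the perfect scheme $X_{\le w}(b)$ or $X(\mu,b)_K$. Then $H^i(X,\CO_X)=0$ and $H^i_{\text{\rm\'et}}(X,\BZ/p^m)=0$ for all $i>0$ and $m\ge1$.
\end{corollary}

\begin{proof}
Write $X$ as an increasing union of bounded closed subsets $Y_j$, cofinal among all such subsets. Since $X$ is locally perfectly of finite type, each point has an open neighborhood contained in some $Y_j$. So $R\Gamma(X,-)=R\varprojlim R\Gamma(Y_j,-)$, for the coefficients $\BF_p$ and $\CO$. For $i>0$, acyclicity says that the system of finite-dimensional spaces $H^i(Y_j,\BF_p)$ is pro-zero. Frobenius acts bijectively on the finite-dimensional space $H^i(Y_j,\CO)$, so the Artin-Schreier sequence gives $H^i(Y_j,\CO)=H^i(Y_j,\BF_p)\otimes k$. All these systems satisfy the Mittag-Leffler condition. This proves the claim for $\CO$ and for $m=1$, and the rest follows by induction on $m$.
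\end{proof}

\subsection{The supersingular locus}
Let $N\ge3$ be prime to $p$. Let $\mathcal S_{g,N}$ be the supersingular locus in the moduli space over $\bar\BF_p$ of principally polarized abelian varieties of dimension $g$ with level $N$ structure. Let $X=X(\mu,b)_K$ be the corresponding basic variety for $\mathrm{GSp}_{2g}$ over $\BQ_p$, at hyperspecial level.

By Rapoport-Zink uniformization (\cite[Theorem 6.30]{RZ}, together with \cite[\S3]{Zh}), the perfection of each connected component $\mathcal S$ of $\mathcal S_{g,N}$ is a free quotient $\Gamma\backslash X^0$. Here $X^0$ is a connected component of $X$, and $\Gamma$ is a torsion-free cocompact $p$-arithmetic lattice in the derived group of $J_b$. This derived group is a quaternionic unitary group of $\BQ_p$-rank $\lfloor g/2\rfloor$.

\begin{corollary}\label{cor:ss}
We have $H^i_{\text{\rm\'et}}(\mathcal S,\BZ/p^m)\cong H^i(\Gamma,\BZ/p^m)$ for all $i$ and $m$. These groups vanish for $i>\lfloor g/2\rfloor$, and $H^i_{\text{\rm\'et}}(\mathcal S,\BQ_p)=0$ unless $i=0$ or $i=\lfloor g/2\rfloor$.
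\end{corollary}

\begin{proof}
Perfection does not change \'etale cohomology. The isomorphism follows from Corollary \ref{cor:O} and the Cartan-Leray spectral sequence of $X^0\to\Gamma\backslash X^0$. The group $\Gamma$ acts freely and cocompactly on a contractible building of dimension $\lfloor g/2\rfloor$. This gives the vanishing in higher degrees, and it shows that $H^i_{\text{\rm\'et}}(\mathcal S,\BQ_p)=H^i(\Gamma,\BQ)\otimes\BQ_p$. By the theorem of Garland and Casselman \cite[Chapter XIII]{BW}, $H^i(\Gamma,\BQ)=0$ for $0<i<\lfloor g/2\rfloor$.
\end{proof}

\end{document}
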